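\documentclass[10pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,fullpage}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\Es}{\operatorname{Es}}
\newcommand{\Cp}{\operatorname{cap}}
\newcommand{\diag}{\operatorname{diag}}

\begin{document}

\title[Universality of the critical loop-soup clusters]{Universality of the critical loop-soup clusters below the upper critical dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the clusters of the metric graph loop-soup of intensity $1/2$ on networks with volume exponent $\alpha$ and Green's function exponent $\nu$, in the whole range $3\nu<2\alpha$ below the upper critical dimension. We show that convergence of the Green's function, at any rate, implies convergence of the clusters, and that the limit kernel determines their limit. This gives conformally invariant limits for uniformly elliptic ergodic random conductances in dimensions $3$, $4$ and $5$, and for long-range networks. We also prove that the one-arm probability is of order $R^{-\nu/2}$ throughout this range.
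\end{abstract}

\maketitle

\section{Introduction}

Every transient electrical network carries a natural percolation model. By a \textit{network} we mean a finite set $V$ with a symmetric positive definite matrix $L$ whose off-diagonal entries are non-positive and whose row sums are non-negative. We write $C_{xy}=-L_{xy}$ for the conductances, $\lambda_x=L_{xx}$, and $G=L^{-1}$ for the Green's function. Let $\phi$ be the centred Gaussian field with covariance $G$. Given $\phi$, open each edge $\{x,y\}$ independently with probability
\begin{equation}\label{open}
1-\exp\big(-2C_{xy}(\phi_x\phi_y)_+\big).
\end{equation}
The connected components are the \textit{clusters}. They are the traces on $V$ of the sign clusters of the Gaussian free field on the metric graph, and also of the clusters of the metric graph loop-soup of intensity $1/2$ \cite{Lu16}. The same rule defines the model on an infinite transient network.

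Lupu \cite{Lu19} proved that on the discrete half-plane the outer boundaries of the outermost clusters converge to $\mathrm{CLE}_4$. Werner \cite{We20} conjectured that the clusters also have a scaling limit on $\Z^3$, $\Z^4$ and $\Z^5$, and Cai and Ding \cite{CD26} recently proved this. Here we ask which features of the network survive in such a limit. The answer is that only the Green's function does.

Throughout, we fix exponents with
\begin{equation}\label{range}
0<3\nu<2\alpha,\qquad\text{and set}\qquad \beta:=\alpha-\nu,\quad d_f:=\alpha-\nu/2 .
\end{equation}
On $\Z^d$ one has $\alpha=d$ and $\nu=d-2$, so \eqref{range} reads $2<d<6$. Distances are written $|x-y|$, whether Euclidean or not, and balls $B(x,s)$ are closed.

We work in three settings. In the first, $X$ is a compact metric space with a measure $m$ such that $m(B(x,s))\asymp s^\alpha$ for $s\le\operatorname{diam}X$, and $g$ is a kernel on $X$, continuous off the diagonal. A sequence of networks $(V_n,G_n)$, with vertex weights $m_n$, \textit{approximates} $(X,m,g)$ if the following hold for some $r_n\to0$, with constants independent of $n$.
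\begin{itemize}
\item $V_n\subset X$ is $cr_n$-separated and $Cr_n$-dense, $m_n(x)\asymp r_n^\alpha$, and $m_n\to m$ weakly.
\item $G_n(x,y)\asymp(r_n+|x-y|)^{-\nu}$ and $\lambda_x\le Cr_n^\nu$.
\item For each $\varepsilon>0$, $G_n(x,y)-g(x,y)\to0$ uniformly over $|x-y|\ge\varepsilon$.
\end{itemize}
We assume no symmetry, no bound on the length of the edges and no rate of convergence.

A cluster $K$ will be represented by the measure
\[
\mu^n_K:=\sum_{x\in K}m_n(x)|\phi_x|\delta_x .
\]
Fix continuous compactly supported functions $f_j$ with values in $[0,1]$ such that $\|\mu\|:=\sup_j 2^{-j}\wedge|\mu(f_j)|$ gives a complete metric for the vague topology on positive measures. A \textit{collection} is an unordered sequence of positive measures with $\|\mu_i\|\to0$, to which infinitely many zeros are added. Collections form a complete separable space for
\[
d^\ast\big((\mu_i),(\mu'_i)\big):=\inf_{\sigma\text{ bijection}}\ \sup_i\|\mu_i-\mu'_{\sigma(i)}\| .
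\]
Our main result is the following.

\begin{thm}\label{ThmMain}
Let $(V_n,G_n)$ approximate $(X,m,g)$.
\begin{enumerate}
\item $(\mu^n_K)_K$ converges in law to a collection $\mathcal C(X,m,g)=(\mu_i)$ whose law does not depend on the approximating sequence.
\item The limit is unchanged if $|\phi_x|$ is replaced by the constant $(\pi G_n(x,x)/2)^{1/2}$.
\item Let $\sigma_i$ be independent uniform signs. For continuous $f$, the series $\sum_i\sigma_i\mu_i(f)$ converges in $L^2$ to a centred Gaussian variable of variance $\iint f(x)g(x,y)f(y)\,m(dx)m(dy)$.
\end{enumerate}
\end{thm}

By (2), the measures $\mu_i$ describe the volumes of the clusters. By (3), they are non-trivial and decompose the continuum field into excursions, as in the planar result of Aru, Lupu and Sep\'ulveda \cite{ALS}. This fails on $\Z^d$ for $d>6$, where the clusters are too small \cite{We20}.

In the second setting $\alpha=d$, and the network is an infinite one on a lattice $\Gamma\subset\R^d$ of covolume $1$.

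\begin{thm}\label{ThmEuc}
Assume that $\lambda_x$ is bounded, that $G(x,y)\asymp(1+|x-y|)^{-\nu}$, and that $n^\nu G(nx,ny)-|x-y|^{-\nu}\to0$ for $x,y\in\Gamma/n$, locally uniformly off the diagonal. Then the three conclusions of Theorem \ref{ThmMain} hold on $\R^d$, with compactly supported test functions, for the measures $n^{-d_f}\sum_{x\in K}|\phi_x|\delta_{x/n}$. The law of the limit $(\mu_i)$ depends only on $(d,\nu)$. For every M\"obius map $\psi$, with scale factor $|\psi'|$,
\[
\big(\psi_\ast(|\psi'|^{d_f}\mu_i)\big)_i\stackrel{(d)}{=}(\mu_i)_i .
\]
\end{thm}

After a deterministic linear change of variables and a normalisation of the conductances, the theorem applies to the following two families.
\begin{itemize}
\item Almost every realisation of stationary ergodic nearest-neighbour conductances on $\Z^d$, $d\in\{3,4,5\}$, bounded above and below. The bounds on $G$ and its H\"older continuity follow from \cite{De}, and its asymptotics from the origin are in \cite{ADS}. Egorov's theorem and the ergodic theorem extend the asymptotics to most starting points, and H\"older continuity to all. Here the clusters also converge as sets (Corollary \ref{CorSets}).
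\item The long-range conductances $C_{xy}=|x-y|^{-d-\beta}$ on $\Z^d$ with $d/3<\beta<\min(d,2)$. The assumptions follow by summing the heat kernel bounds of \cite{BL} and the local limit theorem of \cite{Rv}. This gives, in each dimension $1\le d\le5$, a continuous family of conformally invariant percolation limits.
\end{itemize}

In the third setting we assume no convergence.

\begin{thm}\label{ThmArm}
Consider an infinite connected graph with conductances bounded above and below such that, for the graph distance, $|B(x,R)|\asymp R^\alpha$ and $G(x,y)\asymp(1+|x-y|)^{-\nu}$. Then, uniformly in $x$ and $R\ge1$,
\[
\PP\big(\text{the cluster of $x$ leaves }B(x,R)\big)\asymp R^{-\nu/2}.
\]
\end{thm}

The closest earlier work is that of Cai and Ding \cite{CD26}. On $\Z^d$, $d\in\{3,4,5\}$, they prove convergence of the clusters in Hausdorff distance and conformal invariance, so for the simple random walk the existence and the invariance of a scaling limit are theirs. They also describe the limit in terms of Brownian loops and obtain pointwise $k$-point asymptotics, which we do not address. Their proof, inspired by Kozma \cite{Ko}, requires that the walk converge to Brownian motion at a uniform rate, and they explain how it extends to Voronoi networks. Our proof is independent of theirs and uses neither a rate nor Brownian motion in $\R^d$.

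The lower bound in Theorem \ref{ThmArm} is due to Drewitz, Pr\'evost and Rodriguez \cite{DPR23}. The upper bound was known for $\alpha>2\nu$ \cite{DPR24} and on $\Z^d$, $d\le5$ \cite{CD24}. Rodriguez, Shi and Zhang \cite{RSZ} treat the mean-field range $3\nu\ge2\alpha$. Theorem \ref{ThmArm} settles the remaining range, and thereby verifies there the standing hypothesis of \cite{DPR26}.

Let us describe the method. The planar proof of \cite{Lu19} rests on a connection probability which depends on the network only through an effective conductance. Lupu and Werner \cite{LW18} observed that such invariance under star-mesh transformations can fail once three terminals are involved. We compute the defect exactly. Adding independent Gaussian noise to $\phi_v$ performs a partial star-mesh transformation at $v$, and the derivative of a connection probability in the noise variance is carried by the event that \textit{three} distinct clusters meet at $v$. This event is controlled by the squared harmonic measure of $v$ in its cluster. Under \eqref{range} a random walk can hit the cluster at many scales, and the total defect is polynomially small. We may therefore add noise almost freely. With enough noise, block averages of the field are the free field of a coarser network. This is a Gaussian block-spin transformation in the spirit of Bell and Wilson \cite{BW}. Iterating it, we reach a finite network which converges to a limit determined by $g$.

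Section \ref{secComp} contains the exact computations. In Section \ref{secReg} we prove Theorem \ref{ThmArm} and the insensitivity to noise. In Section \ref{secConv} we prove Theorems \ref{ThmMain} and \ref{ThmEuc}.

\section{Computations on metric graphs}\label{secComp}

In this section the network is arbitrary. We write $\rho_x=|\phi_x|$ and $K_x$ for the cluster of $x$. The \textit{configuration} consists of $\rho$ and the open edges. For functions $f,h$ on $V$, let
\[
\phi(f)=\sum_xf(x)\phi_x,\qquad \mu_K(f)=\sum_{x\in K}f(x)\rho_x,\qquad G(f,h)=\sum_{x,y}f(x)G(x,y)h(y).
\]
The walk $(X_k)_{k<\zeta}$, with law $P_x$, jumps from $y$ to $z$ with probability $C_{yz}/\lambda_y$ and is killed with the remaining probability. A visit to $y$ lasts an exponential time of mean $1/\lambda_y$, so that $G(x,y)$ is the mean time spent at $y$. Let $G_W$ be the Green's function of the walk killed outside $W$. For $K\subset V$ and $v\in K$, set
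\[
f^K(v):=\sum_yf(y)P_y(X\text{ first visits $K$ at }v),\qquad Q_K(f):=G(f,f)-G_{V\setminus K}(f,f).
\]
Then $f^K(v)=f(v)+\sum_{x\notin K}C_{vx}G_{V\setminus K}f(x)$. Since $\phi(f^K)$ is the orthogonal projection of $\phi(f)$ on the span of $(\phi_v)_{v\in K}$,
\begin{equation}\label{proj}
Q_K(f)=G(f,f^K)=\sup_{h\text{ supported on }K}\frac{G(f,h)^2}{G(h,h)} .
\end{equation}

We use four known properties. The first three come from \cite{LJ,Lu16}.

(P1) Given the configuration, the signs of the clusters are independent and uniform. Hence, for all real $f,h$,
\begin{equation}\label{iso}
\E\sum_K\mu_K(f)\mu_K(h)=G(f,h).
\end{equation}

(P2) Reveal the metric graph clusters of some given vertices and the field on them, and let $K$ be their vertex set. On $V\setminus K$ one then sees the model of a network with the same conductances and with Green's function at most $G_{V\setminus K}$.

(P3) The loops that visit no vertex outside $W$ realise the model killed outside $W$. In this coupling the open edges and the metric graph field $\phi^2$ increase with $W$. Disjoint sets have independent configurations. The configurations of the subsets of $W$ are also independent of the field of $V\setminus W$ on the edges meeting $V\setminus W$. Moreover, if $L'$ is a network on $W$ with $L'\ge L$ entrywise on $W\times W$, then its configuration can be coupled below that of $L$. Indeed, the continuous-time loop measure decreases with $L$, and the edges not crossed by a loop are opened with probability $1-e^{-C_{xy}\rho_x\rho_y}$.

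(P4) Let $\ell_t$ be the local time field of an independent metric graph Brownian motion started at $x$, normalised so that at vertices it gives the time spent by the walk. Let $\rho^t=(\phi^2+2\ell_t)^{1/2}$, and let $K^t$ be the vertex set of the component of $x$ in $\{\rho^t>0\}$. For $f,\Psi\ge0$,
\begin{equation}\label{switch}
\E\big[\rho_x\,\mu_{K_x}(f)\,\Psi(K_x,\rho)\big]=E_x\E\int_0^\infty\Psi(K^t,\rho^t)\,d\ell_t(f),\qquad \ell_t(f):=\sum_yf(y)\ell_t^y .
\end{equation}
This is Dynkin's isomorphism \cite[Chapter 8]{MR} on the metric graph, combined with the symmetry of the signs. It is an integrated form of Werner's switching identity \cite{We25}. If $\gamma$ is the set of vertices visited up to time $t$, then $K^t$ contains the union $K[\gamma]$ of the clusters of $\phi$ that meet $\gamma$.

\begin{lemma}\label{LemMom}
For $f,h\ge0$,
\begin{align}
\E\sum_K\mu_K(f)\mu_K(h)^2&\le\sqrt3\,G(f,h)\,G(h,h)^{1/2},\label{upper}\\
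\E\sum_K\mu_K(f)Q_K(f)&\le\E\sum_K\mu_K(f)^3.\label{lower}
\end{align}
If $\Psi\ge0$ is a non-increasing function of a vertex set, then for every $v$,
\begin{equation}\label{visits}
\E\big[\mu_{K_v}(f)\Psi(K_v)\big]\le\sqrt{2/\lambda_v}\,\sum_yf(y)\,E_y\E\sum_{k<\zeta}\1_{X_k=v}\,\Psi\big(K[X_0,\dots,X_k]\big).
\end{equation}
\end{lemma}

\begin{proof}
By (P1), $\E\sum_K\mu_K(f)\mu_K(h)^3\le\E[\phi(f)\phi(h)^3]=3G(f,h)G(h,h)$. Together with \eqref{iso} and the Cauchy--Schwarz inequality, this gives \eqref{upper}.

The conditional mean of $\phi(f)^2$ given $\phi_y$ increases with $\rho_y$. Using this and then (P2),
\[
\E[\rho_y]\,G(f,f)\le\E[\rho_y\phi(f)^2]\le\E\big[\rho_y\big(\mu_{K_y}(f)^2+G(f,f)-Q_{K_y}(f)\big)\big].
\]
Summing against $f(y)$ gives \eqref{lower}.

For \eqref{visits}, apply \eqref{switch} from $y$, with $\1_{\{v\}}$ in place of $f$ and $\Psi/\rho_v$ in place of $\Psi$. A visit to $v$ of duration $e$ contributes at most $\sqrt{2e}$ to $\int d\ell^v_t/\rho^t_v$. The durations have mean $1/\lambda_v$ and are independent of $(X_k)$.
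\end{proof}

The restriction of $G$ to a subset is again the Green's function of a network, called the \textit{trace}. So is $G+\diag(\tau)$ for any $\tau\ge0$: attach a new vertex to each $x$ by a resistance $\tau_x$, and take the trace on the new vertices. We allow $\tau_x=\infty$, meaning that $x$ is removed by taking a trace. Since $1/\lambda_x$ is the variance of $\phi_x$ given the other coordinates, the new network satisfies
\begin{equation}\label{lambda}
\lambda'_x\le(\lambda_x^{-1}+\tau_x)^{-1}.
\end{equation}

For a partition $\pi$ of $V$, let $\pi^{xy}$ and $\pi^{vxy}$ be obtained by merging the blocks of the indicated vertices. If $v,x,y$ lie in three different blocks, set
\[
T_{vxy}F(\pi):=F(\pi^{vxy})-F(\pi^{vx})-F(\pi^{vy})-F(\pi^{xy})+2F(\pi).
\]
Otherwise set $T_{vxy}F(\pi):=0$.

\begin{proposition}\label{PropDer}
Let $F$ be a bounded function of $(\rho_x)_{x\ne v}$ and of the partition that the clusters induce on $V\setminus\{v\}$. Then
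\[
\frac{\partial\,\E[F]}{\partial G(v,v)}=-\frac12\sum_{x,y\neq v}C_{vx}C_{vy}\,\E\big[\rho_x\rho_y\,T_{vxy}F\big].
\]
\end{proposition}

\begin{proof}
Let $J_{xy}=C_{xy}\rho_x\rho_y$. Summing over the signs in \eqref{open} gives the FK representation of \cite{LW16}:
\[
\E[F]=\frac{(\det L)^{1/2}}{(2\pi)^{|V|/2}}\int_{\R_+^V}e^{-\frac12\sum\lambda_x\rho_x^2}Z_F\,d\rho,\qquad
Z_F=\sum_\omega2^{|\pi(\omega)|}F(\pi(\omega))\prod_{e\in\omega}2\sinh J_e\prod_{e\notin\omega}e^{-J_e}.
\]
Here $\omega$ runs over sets of pairs of vertices, and $\pi(\omega)$ is the partition into components. Let $D_{xy}F(\pi)$ be $F(\pi)$ if $x,y$ are in the same block, and $F(\pi^{xy})-F(\pi)$ otherwise. Then
\begin{equation}\label{dJ}
\partial Z_F/\partial J_{xy}=Z_{D_{xy}F}.
\end{equation}
To see this, fix the other edges and call $\pi$ their partition. The sum over the state of $\{x,y\}$ is $2^{|\pi|}e^{J}F(\pi)$ in the first case and $2^{|\pi|}(\sinh J\,F(\pi^{xy})+e^{-J}F(\pi))$ in the second. Differentiate, and use $\cosh J=\sinh J+e^{-J}$.

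When $G(v,v)$ increases at unit speed, $\dot L_{xy}=-L_{xv}L_{vy}$. So $\log\det L$ has derivative $-\lambda_v$ and, for distinct $x,y\ne v$,
\[
\dot\lambda_v=-\lambda_v^2,\qquad\dot\lambda_x=-C_{vx}^2,\qquad\dot C_{vx}=-\lambda_vC_{vx},\qquad\dot C_{xy}=C_{vx}C_{vy}.
\]
Set $\mathsf A=\sum_{x\ne v}C_{vx}\rho_xD_{vx}$ and $\mathsf B=\sum_{x,y\ne v}C_{vx}C_{vy}\rho_x\rho_yD_{xy}$. The derivative of $\E[F]$ is obtained by replacing $Z_F$ in the integral with
\[
\tfrac12(\lambda_v^2\rho_v^2-\lambda_v)Z_F-\lambda_v\rho_vZ_{\mathsf AF}+\tfrac12Z_{\mathsf BF}
=\tfrac12e^{\lambda_v\rho_v^2/2}\,\partial_{\rho_v}^2\big(e^{-\lambda_v\rho_v^2/2}Z_F\big)-\tfrac12Z_{(\mathsf A^2-\mathsf B)F},
\]
where we used $\partial_{\rho_v}Z_F=Z_{\mathsf AF}$ and $\partial_{\rho_v}^2Z_F=Z_{\mathsf A^2F}$, which follow from \eqref{dJ}. Integrating the first term in $\rho_v$ leaves a multiple of $Z_{\mathsf AF}$ at $\rho_v=0$. This vanishes, because $v$ is then isolated and attaching it to a block does not change $F$.

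It remains to check that $D_{vx}D_{vy}-D_{xy}=T_{vxy}$. If $v$ shares a block with $x$ or $y$, then $D_{vx}D_{vy}F(\pi)=D_{xy}F(\pi)$. If $x$ and $y$ share a block not containing $v$, both equal $F(\pi)$. If the three blocks differ, $D_{vx}D_{vy}F(\pi)=F(\pi^{vxy})-F(\pi^{vx})-F(\pi^{vy})+F(\pi)$.
\end{proof}

We apply this to a Poisson sample of the clusters. Let $f_1,\dots,f_q\ge0$, $f=\sum_if_i$ and $\kappa>0$. Given the configuration, put at each $x$ independent Poisson numbers of marks of colours $i=1,\dots,q$, with means $\kappa f_i(x)\rho_x$. Each cluster gets a vector of mark counts. Let $\Xi$ be the multiset of those vectors that are non-zero.

\begin{lemma}\label{LemRate}
If $f(v)=0$, then for every set $\mathcal A$,
\[
\Big|\frac{\partial\,\PP(\Xi\in\mathcal A)}{\partial G(v,v)}\Big|\le\frac32\kappa^3\,\E\big[\mu_{K_v}(f)\,f^{K_v}(v)^2\big].
\]
\end{lemma}

\begin{proof}
Let $F$ be the conditional probability of $\Xi\in\mathcal A$ given the configuration. For fixed marks, $T_{vxy}\1_{\Xi\in\mathcal A}$ is at most $3$ in absolute value, and it vanishes if one of the three clusters has no mark. Thus $|T_{vxy}F|\le3\kappa^3\mu_{K_v}(f)\mu_{K_x}(f)\mu_{K_y}(f)$. Apply (P2) and \eqref{iso}, first given the clusters of $v$ and $x$, then given the cluster of $v$. This yields
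\[
\E\big[\rho_x\rho_y|T_{vxy}F|\big]\le3\kappa^3\,\E\big[\mu_{K_v}(f)\,G_{V\setminus K_v}f(x)\,G_{V\setminus K_v}f(y)\big].
\]
Now sum against $C_{vx}C_{vy}$.
\end{proof}

\section{Estimates on regular networks}\label{secReg}

In this section the mesh is $1$. A network is \textit{$\Lambda$-regular of size $N$} if $V$ has a pseudo-distance of diameter at most $N$ and a subset $V_0$, the \textit{core}, such that for all $x,y\in V$:
\begin{itemize}
\item $|B(x,s)|\le\Lambda s^\alpha$ for $s\ge1$, and $|B(x,s)\cap V_0|\ge\Lambda^{-1}s^\alpha$ for $\Lambda\le s\le N$;
\item $G(x,y)\ge\Lambda^{-1}(1+|x-y|)^{-\nu}$, and $G(x,y)\le\Lambda(1+|x-y|)^{-\nu}$ unless $x=y\notin V_0$;
\item $\lambda_xG(x,x)\le\Lambda$.
\end{itemize}
Vertices outside the core may thus carry any amount of noise. Constants depend only on $\alpha,\nu,\Lambda$ and the number $q$ of colours, unless stated otherwise.

The definition gives $\lambda_x\le C$ and $G\1_{V_0\cap B(x,s)}\le Cs^\beta$. The mean number of visits to any vertex is at most $\Lambda$, so $E_x\zeta\le CN^\alpha$. Since $G(y,z)-G_W(y,z)\le\max_{w\notin W}G(w,z)$, there is a constant $A\ge2$ such that
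\begin{equation}\label{killed}
G_{B(x,As)}(y,z)\ge\tfrac12G(y,z)\qquad\text{for }s\ge1\text{ and }y,z\in B(x,s).
\end{equation}
Let $\Cp(K)$ be the supremum of $\|h\|_1^2/G(h,h)$ over $h\ge0$ supported on $K$. Killing increases capacities. By \eqref{killed} and the last exit decomposition, if $K\cup\{y\}\subset B(x,s)$ then
\begin{equation}\label{hit}
P_y\big(X\text{ visits $K$ before leaving }B(x,As)\big)\ge cs^{-\nu}\Cp(K).
\end{equation}

The next lemma is where \eqref{range} enters, in the form $d_f>\nu$.

\begin{lemma}\label{LemFat}
There are $s_0,\varepsilon_0,p_0>0$ with the following property. Let $x\in V$ and $s_0\le s\le N$, and consider the model killed outside $B(x,s)$. With probability at least $2p_0$, an independent walk from $x$ visits, before leaving $B(x,s)$, a cluster $K$ such that
\begin{equation}\label{fat}
\mu_K(\1_{V_0})\ge\varepsilon_0s^{d_f}\qquad\text{and}\qquad\Cp(K)\ge\varepsilon_0s^\nu .
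\end{equation}
\end{lemma}

\begin{proof}
Let $G'=G_{B(x,s)}$ and $f=s^{-d_f}\1_{V_0\cap B(x,s/A)}$. By \eqref{killed}, $G'f\asymp s^{-\nu/2}$ on the support of $f$, and $G'(f,f)\asymp1$. For a cluster meeting this support, let $h_K=f\rho\1_K$, $a_K=\mu_K(f)$ and $\mathcal E_K=G(h_K,h_K)$.

Let $u$ run over the numbers $2^{-j}s\ge\Lambda$, $j\ge0$, and let $f_{z,u}=f\1_{B(z,2u)}$. Two points at distance at most $u$ lie together in at least $cu^\alpha$ of the balls $B(z,2u)$, $z\in V_0$. Hence
\[
\mathcal E_K\le C\sum_uu^{-\nu-\alpha}\sum_{z\in V_0}\mu_K(f_{z,u})^2 .
\]
We have $G'(f_{z,u},f_{z,u})^{1/2}\le C(u/s)^{d_f}$ and $\sum_zG'(f,f_{z,u})\le Cu^\alpha$. So \eqref{upper} gives
\begin{equation}\label{energy}
\E\sum_Ka_K\mathcal E_K\le C\sum_uu^{-\nu}(u/s)^{d_f}\le Cs^{-\nu}.
\end{equation}
By \eqref{proj} for $G'$, $Q_K(f)\ge G'(f,h_K)^2/\mathcal E_K\ge cs^{-\nu}a_K^2/\mathcal E_K$. Then \eqref{lower}, the Cauchy--Schwarz inequality, \eqref{iso} and \eqref{energy} give
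\[
\E\sum_Ka_K^3\ \ge\ cs^{-\nu}\,\E\sum_K\frac{a_K^3}{\mathcal E_K}\ \ge\ cs^{-\nu}\frac{(\E\sum_Ka_K^2)^2}{\E\sum_Ka_K\mathcal E_K}\ \ge\ c .
\]
Clusters with $a_K<\varepsilon$ contribute at most $C\varepsilon$ to the left side, and $\E(\sum_Ka_K^3)^2\le\E\phi(f)^6\le C$. Therefore $\PP(\max_Ka_K\ge\varepsilon)\ge c$ for a small constant $\varepsilon$. By \eqref{energy} and Markov's inequality, with probability at least $c/2$ some cluster has $a_K\ge\varepsilon$ and $\mathcal E_K\le Cs^{-\nu}$. Its intersection with $B(x,s/A)$ has capacity at least $cs^\nu$, and \eqref{hit} concludes.
\end{proof}

Cut the walk into \textit{$s$-pieces}: a piece that starts at $x$ ends just before the walk leaves $B(x,s)$, and the next piece starts at the exit point. Being killed counts as a jump to infinite distance. Given an independent loop-soup, a piece starting at $x$ is \textit{fat} if it visits a cluster satisfying \eqref{fat} in the model killed outside $B(x,s)$. It is \textit{promising} if its conditional probability of being fat, given the walk, is at least $p_0$. By Lemma \ref{LemFat}, each piece is promising with probability at least $p_0$, given the past.

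Going through the pieces in order, \textit{select} a piece if it is promising and starts at distance more than $10s$ from the starting points of all earlier selected pieces. By (P3), given the walk, the selected pieces are fat independently of each other. For a given integer $l\ge1$, call a piece \textit{early} if fewer than $l$ pieces were selected before it.

\begin{lemma}\label{LemPieces}
Let $s_0\le s\le N$ and $u\ge s$. The mean number of $s$-pieces starting in a given ball of radius $u$ is at most $C(u/s)^\beta$. The mean number of early pieces is at most $Cl$. If $Y$ is either count and $\bar y$ is the corresponding bound, then $\sum_{i\ge1}P(Y\ge i)^{1/p}\le Cp\bar y$ for all $p\ge1$.
\end{lemma}

\begin{proof}
By \eqref{killed}, each piece spends a mean time at least $cs^\beta$ in $V_0$. The whole walk spends a mean time at most $Cu^\beta$ in the part of $V_0$ inside a ball of radius $2u$. This gives the first bound.

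By that bound, on average at most $Cl$ early pieces start within distance $10s$ of an earlier selected starting point. Every other early piece is selected with probability at least $p_0$, so there are on average at most $l/p_0$ of them.

Both bounds also hold for the remaining count, given the past at the start of any piece. Iterating Markov's inequality gives $P(Y>j\lceil2\bar y\rceil)\le2^{-j}$, and the last claim follows.
\end{proof}

As a first consequence, small clusters carry little of the field.

\begin{lemma}\label{LemDust}
For each $\delta>0$ there is $\varepsilon>0$ such that $\E\sum_K(\mu_K(f)\wedge\varepsilon)^2\le\delta$ for all large $N$, where $f=N^{-d_f}\1_{V_0}$.
\end{lemma}

\begin{proof}
Let $a=\varepsilon_0(s/N)^{d_f}$. Apply \eqref{switch} with $\Psi=\1_{\mu_K(f)<a}$ and sum against $f(x)$. The time spent in early $s$-pieces contributes at most $\|f\|_1N^{-d_f}Cls^\beta$. At any later time $l$ pieces have been selected, and $\Psi$ vanishes if one of them is fat. Thus
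\[
\E\sum_K\mu_K(f)^2\1_{\mu_K(f)<a}\le Cl(s/N)^\beta+C(1-p_0)^l .
\]
Choose $l$ large and then $s/N$ small. The other clusters contribute at most $(\varepsilon/a)^2G(f,f)$, which is small for small $\varepsilon$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmArm}]
The lower bound is in \cite{DPR23}. Let $U(R)=\sup_x\E[\rho_x\1_{K_x\not\subset B(x,R)}]$. By the Harris inequality for the loop-soup, it is enough to show that $U(R)\le CR^{-\nu/2}$. As in \cite{DPR24}, we treat large and small clusters separately.

Fix a vertex $o$ and a large integer $R$. We work in the trace on $B(o,16R)$. It is regular with $V_0=V$, and it differs from the graph only at its boundary. Let $W=B(o,4R)$, $S=V\setminus B(o,8R)$, $s=\lfloor R/M\rfloor$ and $a=\varepsilon_0s^{d_f}$, where $M$ is a large integer. By \eqref{iso},
\[
\E\big[\rho_o\1_{\mu_{K_o}(\1_W)\ge a}\big]\le G\1_W(o)/a\le C(M)R^{-\nu/2}.
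\]
For the other case, apply \eqref{switch} with $f=\1_S$ and $\Psi=\1_{\mu_K(\1_W)<a}/\mu_K(\1_S)$. Writing $\mu^t(h)=\sum_{x\in K^t}h(x)\rho^t_x$, we get
\begin{equation}\label{thin}
\E\big[\rho_o\1_{K_o\cap S\ne\emptyset}\1_{\mu_{K_o}(\1_W)<a}\big]=E_o\E\int\frac{\1_{\mu^t(\1_W)<a}}{\mu^t(\1_S)}\,d\ell_t(\1_S).
\end{equation}
Let $\mathcal B$ be the event that none of the first $M$ $s$-pieces is fat. These pieces and their balls lie in $B(o,3R)$, and the integral in \eqref{thin} vanishes outside $\mathcal B$. By Lemma \ref{LemPieces}, $\PP(\mathcal B)\le Cl/M+(1-p_0)^l$ for every $l$. So $\PP(\mathcal B)\le\delta$ if $M$ is large in terms of $\delta$.

Let $\sigma_1<\sigma_1'<\sigma_2<\dots$ be the successive hitting times of $\{z:|z-o|=6R\}$ and of $W$. The measure $d\ell_t(\1_S)$ is carried by the intervals $[\sigma_i,\sigma'_i)$. On such an interval, $\mu^t(\1_S)$ can only decrease if we keep just the path after $\sigma_i$ and the field of the model killed outside $V\setminus W$. That field is independent of $\mathcal B$ by (P3). Apply the strong Markov property at $\sigma_i$, and then \eqref{switch} from right to left in the killed network. The $i$-th interval contributes at most
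\[
\PP(\mathcal B,\sigma_i<\infty)\max_{|z-o|=6R}\E\big[\rho_z\1_{K_z\cap S\neq\emptyset}\big]\le\PP(\mathcal B,\sigma_i<\infty)\,U(R).
\]
As in Lemma \ref{LemPieces}, the mean number of finite $\sigma_i$, given the past at $\sigma_1$, is at most $C$. We obtain, for large $R$,
\[
U(8R)\le C(\delta)R^{-\nu/2}+C\delta\,U(R).
\]
Take $\delta$ with $8^{\nu/2}C\delta\le1/2$. Then $R^{\nu/2}U(R)$ is bounded along the powers of $8$, and $U$ is non-increasing.
\end{proof}

We return to regular networks. Let $\eta=\min(1/2,\nu/(8\beta+8))$, and let $T(x,s)$ be the exit time of $B(x,s)$. Define the escape probability
\[
\Es(K,x):=P_x\big(X_k\notin K\text{ for }1\le k\le T(x,N^{1-\eta})\big).
\]

\begin{lemma}\label{LemEsc}
There is $c_0\in(0,\eta\beta]$ such that, for every $y$,
\[
E_y\E\,\#\big\{k<\zeta:\ \Es(K[X_0,\dots,X_k],X_k)>N^{-c_0}\big\}\le CN^{\nu/4}.
\]
\end{lemma}

\begin{proof}
We may assume that $N$ is large. Let $M\ge6A$ be a large constant, $l=\lceil(\log M)^2\rceil$ and $R_j=s_0M^j$. Let $n$ be maximal with $3AR_n\le N^{1-\eta}$.

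\textit{Step 1: a tree of pieces.} Cut the walk into $R_n$-pieces, called pieces of level $n$. Recursively, cut each piece of level $j+1$ into $R_j$-pieces, its \textit{children}. The last child ends together with its parent. The selection procedure is run afresh inside each parent. A child is \textit{good} if it is neither early nor one of the last two children. Let $\mathsf g(k)$ be the number of levels $0\le j<n$ at which the time $k$ lies in a good piece. We claim that
\begin{equation}\label{count}
E_y\#\{k:\mathsf g(k)\le\eta n\}\le CN^{\eta(2\beta+1)} .
\end{equation}

Give a piece of level $0$ a weight equal to its number of steps. Give any other piece the sum of the weights of its children, those of good children being multiplied by $M^{-\beta}$. Fix $p>\max(1,2\beta/\eta)$. Let $w_j$ be the supremum of the $L^p$ norm of the weight of a piece of level $j$, over all starting points $x$ and all stopping times at most $T(x,R_j)$ at which the piece may end. Then $w_0\le C(p)$.

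Whether the $i$-th child exists, and whether it is early, are known when it starts. So the weight of the $i$-th child, restricted to such an event of probability $P$, has norm at most $P^{1/p}w_j$. We bound separately the early children, the last two children, and all the children with the factor $M^{-\beta}$. For the last two we use that the $p$-th power of a maximum is at most the sum of the $p$-th powers. Minkowski's inequality and Lemma \ref{LemPieces} give
\[
w_{j+1}\le\big(Cpl+2(CM^\beta)^{1/p}+Cp\big)w_j\le M^\eta w_j
\]
for large $M$. There are on average at most $C(N/R_n)^\beta\le CN^{\eta\beta}$ pieces of level $n$. Hence $E_y\sum_kM^{-\beta\mathsf g(k)}\le CN^{\eta\beta}M^{\eta n}$. Since $M^n\le N$, this implies \eqref{count}.

\textit{Step 2: the past.} Fix $k$ and $\gamma=(X_0,\dots,X_k)$, and let $x=X_k$. Let $I$ be the set of levels $j<n$ at which the piece containing $k$ is not early. It is determined by $\gamma$. For $j\in I$, this piece has $l$ earlier selected siblings, and at least $l-1$ of them start at distance more than $5R_j$ from $x$. Their balls of radius $R_j$ are disjoint and lie in $B(x,3R_{j+1})\setminus B(x,4R_j)$. These annuli are disjoint for different $j$. Let $I_0$ be the set of $j\in I$ for which one of these siblings is fat. By independence, for large $M$,
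\[
\PP\big(|I\setminus I_0|\ge\eta n/2\ \big|\ \gamma\big)\le2^n(1-p_0)^{(l-1)\eta n/2}\le M^{-2\alpha n}\le CN^{-\alpha}.
\]
As $E_y\zeta\le CN^\alpha$, this event occurs for a bounded mean number of times $k$. We discard these times.

\textit{Step 3: the future.} For a walk started at $x$, let $I'$ be the set of $j<n$ such that its position at time $T(x,R_j/2)$ is in $B(x,2R_{j+1})$. Suppose that $j\in I_0$, and that at this time we find $j\in I'$. By \eqref{hit} and \eqref{fat}, the walk then visits $K[\gamma]$ before time $T(x,3AR_{j+1})\le T(x,R_{j+2}/2)$ with conditional probability at least $\varepsilon_1=cM^{-\nu}$. For levels of the same parity these attempts take place one after the other. Therefore
\[
\Es(K[\gamma],x)\le2(1-\varepsilon_1)^{\eta n/4}+P_x(|I\cap I'|\le\eta n).
\]
Choose $c_0\le\min(\eta,\eta\beta)$ so that the first term is at most $N^{-c_0}/2$.

Take for this walk the continuation of $X$ after time $k$. If $k$ lies in a good piece of level $j$, then $j\in I\cap I'$. Indeed, the next two siblings start more than $R_j$ apart. So the walk leaves $B(x,R_j/2)$ before the parent ends, and the parent stays in $B(x,2R_{j+1})$. Thus $\mathsf g(k)\le|I\cap I'|$.

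At a time $k$ that is counted in the lemma and was not discarded, we therefore have $P_y(\mathsf g(k)\le\eta n\mid\gamma)\ge N^{-c_0}/2$. By \eqref{count}, the mean number of such times is at most $CN^{\eta(2\beta+2)}\le CN^{\nu/4}$.
\end{proof}

For $\mathbf f=(f_1,\dots,f_q)$, let $\mathcal P(G;\mathbf f)$ be the law of the collection of vectors $(\mu_K(f_1),\dots,\mu_K(f_q))_K$. We compare such collections by the analogue of $d^\ast$ built on the supremum norm of $\R^q$, and their laws by the Prokhorov distance $d_P$. By \eqref{iso},
\begin{equation}\label{move}
d_P\big(\mathcal P(G;\mathbf f),\mathcal P(G;\mathbf f')\big)^3\le\sum_iG(f_i-f_i',f_i-f_i').
\end{equation}

\begin{proposition}\label{PropNoise}
Let $G$ be $\Lambda$-regular of size $N$. Let $\tau:V\to[0,\infty]$ be at most $\Lambda$ on $V_0$, and let $0\le f_i\le\Lambda N^{-d_f}\1_{V_0}$. Then
\[
d_P\big(\mathcal P(G;\mathbf f),\mathcal P(G+\diag(\tau);\mathbf f)\big)\le CN^{-c}.
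\]
\end{proposition}

\begin{proof}
By \eqref{lambda}, all the networks $G+\diag(\tau')$ with $0\le\tau'\le\tau$ are $2\Lambda$-regular with core $V_0$. In each of them $f=\sum_if_i$ satisfies $\|f\|_1\le CN^{\nu/2}$ and $Gf\le CN^{-\nu/2}$.

Assume first that $\tau=0$ on the support of $f$. Work in the network $G+\diag(\tau\wedge t)$, whose Green's function we still denote by $G$, and set
\[
\mathcal I(t):=\sum_{v:\tau_v>t}\E\big[\mu_{K_v}(f)f^{K_v}(v)^2\big].
\]
The vertices in this sum satisfy $f(v)=0$ and $\lambda_v\le C/(1+t)$. The ratio $f^K(v)/\lambda_v$ is the mean time integral of $f$ along the walk from $v$ until it returns to $K$. Splitting at $T(v,N^{1-\eta})$,
\[
f^K(v)\le C\lambda_vN^{-\nu/2}\big(N^{-\eta\beta}+\Es(K,v)\big).
\]
Consequently
\begin{equation}\label{split}
f^K(v)^2\le C\lambda_vN^{-\nu/2-c_0}f^K(v)+C\lambda_v^2N^{-\nu}\1_{\Es(K,v)>N^{-c_0}} .
\end{equation}
By \eqref{proj}, $Q_K(f)\ge cN^{-\nu}\|f\|_1\|f^K\|_1$. By \eqref{upper} and \eqref{lower},
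\[
\E\sum_K\mu_K(f)Q_K(f)\le\sqrt3\,G(f,f)^{3/2}\le CN^{-\nu/2}\|f\|_1 .
\]
So $\E\sum_K\mu_K(f)\|f^K\|_1\le CN^{\nu/2}$, which controls the first term of \eqref{split}. For the second we use \eqref{visits} and Lemma \ref{LemEsc}. We get
\[
\mathcal I(t)\le CN^{-c_0}(1+t)^{-1}+CN^{-\nu/4}(1+t)^{-3/2}.
\]
Also, \eqref{visits} with $\Psi=1$ gives $\mathcal I(t)\le CN^\alpha t^{-3/2}$, which we use for $t>N^{2\alpha+2}$. Hence $\int_0^\infty\mathcal I(t)\,dt\le CN^{-c_1}$ for some $c_1>0$.

As $t\to\infty$, a vertex with $\tau_v=\infty$ has conductances $O(1/t)$ and a field of order $\sqrt t$. So its edges to the vertices with finite $\tau$ are closed with probability tending to $1$, while the conductances between the latter converge to those of $G+\diag(\tau)$. By Lemma \ref{LemRate}, the laws of $\Xi$ in the initial and final networks are within $C\kappa^3N^{-c_1}$ in total variation.

Take $\kappa=N^{c_1/6}$. A Poisson variable of mean $u$ has centred moment of order $2p$ at most $C(p)(u+u^p)$. For even $p$ we have $\E\sum_K\mu_K(f)^p\le\E\phi(f)^p\le C(p)$. So, in both networks, the distance between $\Xi/\kappa$ and $(\mu_K(\mathbf f))_K$ has moment of order $2p$ at most $C(p)(\kappa^{1-2p}N^{\nu/2}+\kappa^{-p})$. Choosing $p$ large proves the proposition in this case.

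In general, choose $S\subset V$ uniformly at random. The mean energy of $f_i-2f_i\1_S$ in the final network is $\sum_xf_i(x)^2(G(x,x)+\tau_x)\le CN^{-\beta}$. Fix $S$ for which all these energies are at most $CN^{-\beta}$. They are no larger in networks with less noise. By \eqref{move}, we may exchange $\mathbf f$, $2\mathbf f\1_S$ and $2\mathbf f\1_{V\setminus S}$ at cost $CN^{-\beta/3}$. Now add the noise on $S$ using $2\mathbf f\1_{V\setminus S}$, and then the remaining noise using $2\mathbf f\1_S$.
\end{proof}

\section{Convergence of the clusters}\label{secConv}

Let $(V_n,G_n)$ approximate $(X,m,g)$, with $\operatorname{diam}X=1$ without loss of generality. We say that a network is \textit{regular at mesh $r$} if it becomes regular of size $1/r$ when distances are divided by $r$ and $G$ is multiplied by $r^\nu$. In these units Proposition \ref{PropNoise} allows a noise $O(r^{-\nu})$ and functions $f_i=O(r^\alpha)$ on the core, and its error is $Cr^c$.

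Let $b\ge12$ and $s_k=b^{-k}$. By \cite[Theorem 2.2]{HK}, there are nested finite Borel partitions $\mathcal Q_k$ of $X$ into \textit{cubes}, with $s_k$-separated centres $z_Q$, such that $B(z_Q,s_k/4)\subset Q\subset B(z_Q,2s_k)$. Define $k_n$ by $b\le s_{k_n}/r_n<b^2$. For large $b$, each cube of $\mathcal Q_{k_n}$ contains of order $(s_{k_n}/r_n)^\alpha$ vertices. Let $\bar m_n$ be the measure that shares the mass $m(Q)$ of each such cube equally among its vertices. For $k\le k_n$ and $Q,Q'\in\mathcal Q_k$, set
\[
H^n_k(Q,Q'):=\frac{G_n(\1_Q\bar m_n,\1_{Q'}\bar m_n)}{m(Q)m(Q')}+\tau s_k^{-\nu}\1_{Q=Q'} .
\]

\begin{lemma}\label{LemRG}
The constants $\tau$ and $b$ can be chosen so that every $H^n_k$, $0\le k\le k_n$, is the Green's function of a network. If $f_1,\dots,f_q:X\to[0,1]$ are constant on the cubes of $\mathcal Q_k$, then
\[
d_P\big(\mathcal P(G_n;\mathbf f\bar m_n),\mathcal P(H^n_k;\mathbf fm)\big)\le Cs_k^c,
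\]
where $f_im$ is the function $Q\mapsto f_i(z_Q)m(Q)$.
\end{lemma}

\begin{proof}
We pass from a network $(V,H)$ of mesh $r$ to $H^n_j$, of mesh $s=s_j$, for $j=k_n,\dots,k$. Here $(V,H,r)$ is $(V_n,G_n,r_n)$ in the first step, and $(\mathcal Q_{j+1},H^n_{j+1},s_{j+1})$ afterwards. A cube is located at its centre. For $Q\in\mathcal Q_j$, let $p_Q$ be the probability measure on the vertices of $V$ in $Q$ that is proportional to their masses. There is $\Lambda_1$, independent of $b$, $\tau$, $n$ and $j$, such that:
\begin{itemize}
\item a ball of radius $u\ge r$ contains at most $\Lambda_1(u/r)^\alpha$ vertices, and $p_Q\le\Lambda_1(r/s)^\alpha$;
\item $\Lambda_1^{-1}\le H(x,y)(r+|x-y|)^\nu\le\Lambda_1+\tau\1_{x=y}$.
\end{itemize}
We will choose $\theta\ge1$ in terms of $\Lambda_1$, then $\tau$, and finally $b$ with $b^\beta\ge\tau$. Let $t=\theta s^\beta r^{-\alpha}$, so that $\tau r^{-\nu}\le t/\theta$.

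We first show that the noise $t$ creates long edges. With $L=H^{-1}$, we have $(H+t)^{-1}=t^{-1}-t^{-2}(L+t^{-1})^{-1}$. Let $x\ne y$ lie in the same cube $Q$, and let $W=B(x,4As)$, where $A=A(\Lambda_1)$ is as in \eqref{killed}. Killing outside $W$ and using the resolvent identity, we see that the conductance $C'_{xy}$ of $H+t$ satisfies
\[
t^2C'_{xy}\ge H_W(x,y)-\frac1t\sum_{z\in W}H(x,z)H(z,y).
\]
For each $z$, one of $H(x,z)$ and $H(z,y)$ is at most $C(\Lambda_1)H(x,y)$. Moreover $\sum_{z\in W}(H(x,z)+H(z,y))\le C(\Lambda_1)t/\theta$. So for large $\theta$,
\begin{equation}\label{long}
C'_{xy}\ge\frac{H(x,y)}{4t^2}\ge c(\Lambda_1)\,\theta^{-2}(r/s)^{2\alpha}s^\nu .
\end{equation}

Next we trade part of these edges for one star in each cube. Let $\tau'=0$ in the first step and $\tau'=\tau r^{-\nu}$ afterwards. Set
\[
a_Q:=\tau s^{-\nu}-(t+\tau')\sum_xp_Q(x)^2\ \ge\ (\tau-2\theta\Lambda_1)s^{-\nu}.
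\]
By \eqref{long}, we can choose $\tau$ so that $a_Q\ge s^{-\nu}$ and $p_Q(x)p_Q(y)/a_Q\le C'_{xy}$ for all $x\neq y$ in $Q$. Let $\phi$ have covariance $H+t$, and let $\phi_Q=\phi(p_Q)+\sqrt{a_Q}\,\xi_Q$ with independent standard Gaussian variables $\xi_Q$. The inverse covariance of the resulting field on $V\sqcup\mathcal Q_j$ is the quadratic form
\[
\langle\phi,(H+t)^{-1}\phi\rangle+\sum_Qa_Q^{-1}\big(\phi_Q-\phi(p_Q)\big)^2 .
\]
Its off-diagonal entries are non-positive by the choice of $\tau$, and the second term has zero row sums. So the covariance $\widehat H$ of this field is the Green's function of a network. Its trace on $V$ is $H+t$. By the definition of $a_Q$, its trace on $\mathcal Q_j$ is $H^n_j$, which is therefore a Green's function.

Since $s/r\le b^2$, both $H$ and $\widehat H$ are regular at mesh $r$, with a constant independent of $n$ and $j$. For $\widehat H$, either $V$ or $\mathcal Q_j$ can serve as the core. We apply Proposition \ref{PropNoise} three times: to compare $H$ with $H+t$, then $\widehat H$ with its trace on $V$, and then $\widehat H$ with its trace on $\mathcal Q_j$. Between the last two comparisons we move the test functions from $V$ to $\mathcal Q_j$ inside $\widehat H$, using \eqref{move}. The energy of the difference is $\sum_Qf_i(z_Q)^2m(Q)^2a_Q\le Cs^\beta$. One step thus costs at most $Cs_j^c$, and we sum over $j\ge k$.
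\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmMain}]
Consider measures on $V_n$ with atoms $O(r_n^\alpha)$ that converge weakly. Their mutual energies for $G_n$ converge to those of their limits for $g$, because pairs at distance less than $\varepsilon$ contribute $O(\varepsilon^\beta+r_n^\beta)$. This has two consequences. First, for fixed $k$, the matrix $H^n_k$ converges to
\[
H_k(Q,Q')=\frac1{m(Q)m(Q')}\int_Q\int_{Q'}g\,dm\,dm+\tau s_k^{-\nu}\1_{Q=Q'} .
\]
Second, for continuous $f$, the energy of $fm_n-f\bar m_n$ tends to $0$.

Let $f_1,\dots,f_q$ be continuous with values in $[0,1]$, and let $f_i^{(k)}=f_i(z_Q)$ on each $Q\in\mathcal Q_k$. On a fixed finite set, the law of the configuration is continuous in the positive definite matrix $G$. So Lemma \ref{LemRG} and \eqref{move} give
\[
\limsup_{n\to\infty}d_P\big(\mathcal P(G_n;\mathbf fm_n),\mathcal P(H_k;\mathbf f^{(k)}m)\big)\le Cs_k^c+C\max_i\|f_i-f_i^{(k)}\|_\infty^{2/3}.
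\]
The right side tends to $0$ as $k\to\infty$, so $\mathcal P(G_n;\mathbf fm_n)$ is a Cauchy sequence. The functions $f_j$ with $j>q$ affect $d^\ast$ by at most $2^{-q}$. Hence the laws of $(\mu_K^n)_K$ form a Cauchy sequence, and they converge. Interlacing two approximating sequences gives a third one, so the limit does not depend on the sequence. This proves (1).

For (2), let $\chi_x=\phi_x-(\pi G_n(x,x)/2)^{1/2}\operatorname{sgn}\phi_x$, and let $\varrho_{xy}$ be the correlation of $\phi_x$ and $\phi_y$. Then
\[
0\le\E[\chi_x\chi_y]=\sqrt{G_n(x,x)G_n(y,y)}\,(\arcsin\varrho_{xy}-\varrho_{xy})\le\varrho_{xy}^2\,G_n(x,y).
\]
Since $\varrho_{xy}\to0$ away from the diagonal, $\E[\chi(fm_n)^2]\to0$. By (P1), this is the mean of the sum over all clusters of the squared difference between the two versions of $\mu_K^n(f)$.

For (3), write $\phi(fm_n)=\sum_K\sigma_K\mu^n_K(f)$, where $\sigma_K$ is the sign of $K$. For all but countably many $\varepsilon$, the sum over clusters of mass larger than $\varepsilon$ converges in law to the corresponding sum for $(\mu_i)$. By Lemma \ref{LemDust}, the remainder has small $L^2$ norm for small $\varepsilon$, uniformly in large $n$. By Fatou's lemma the same holds for $(\mu_i)$. So $\sum_i\sigma_i\mu_i(f)$ converges in $L^2$, and it is the limit in law of the Gaussian variables $\phi(fm_n)$.
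\end{proof}

To reach the whole space, we compare a network with its traces.

\begin{lemma}\label{LemLoc}
Let $W$ be a finite subset of a possibly infinite network, let $f_1,\dots,f_q\ge0$ be supported on $W$, and let $f=\sum_if_i$. The collections $(\mu_K(\mathbf f))_K$ of the network and of its trace on $W$ can be coupled and matched so that the sum of the squared distances has mean at most $8\,(G(f,f)-G_W(f,f))$.
\end{lemma}

\begin{proof}
By (P3), both models dominate the one killed outside $W$. For an infinite network this, as well as \eqref{iso}, follows by taking an increasing limit of killed networks.

Consider either of the two dominations. A large cluster, of mass $a=\mu_K(f)$, contains small clusters of masses $a_1\ge a_2\ge\dots$ with $\sum_ja_j\le a$. Match it with the first one, and match the others with zeros. The sum of the squared distances is at most
\[
(a-a_1)^2+\sum_{j\ge2}a_j^2\le2a(a-a_1)\le2\Big(a^2-\sum_ja_j^2\Big).
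\]
By \eqref{iso}, the total has mean at most $2(G(f,f)-G_W(f,f))$. Compose the two matchings.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmEuc}]
On $\Gamma/n$, let $G_n(x,y)=n^\nu G(nx,ny)$ and $m_n=n^{-d}$. Let $g(x,y)=|x-y|^{-\nu}$. If $X$ is a closed ball or annulus, the traces on $W=X\cap\Gamma/n$ approximate $(X,dx,g)$.

Let $f\geq0$ be continuous and compactly supported. For $X=B(0,R)$ with $R$ large, $G_n-(G_n)_W\le CR^{-\nu}$ on the support of $f$. If the support avoids $0$, the same bound holds for $X_R=\{1/R\le|x|\le R\}$ and large $n$. Indeed, the walk from a point $x$ of the support visits $B(0,1/R)$ with probability at most $G_n(x,0)/\min_{|z|\le1/R}G_n(z,0)\le CR^{-\nu}$.

By Lemma \ref{LemLoc} and Theorem \ref{ThmMain}, the laws of the whole-space collections form a Cauchy sequence. Their limit is also the limit of $\mathcal C(X,dx,g)$ along any balls exhausting $\R^d$, so it depends only on $(d,\nu)$. For test functions supported away from $0$, it is the limit of $\mathcal C(X_R,dx,g)$ as well. The quantity $(\sum_K(\mu_K(f)\wedge\varepsilon)^2)^{1/2}$ is $1$-Lipschitz for the $\ell^2$ distance, so Lemma \ref{LemLoc} also transfers Lemma \ref{LemDust} to the whole space. Conclusions (2) and (3) now follow as before. By \eqref{iso}, a given point is almost surely charged by no $\mu_i$.

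It remains to prove the invariance, for similarities and for the inversion $\psi(x)=x/|x|^2$. A similarity of ratio $a$ sends an approximating sequence on a ball to one on the image ball, once $G_n$ is multiplied by $a^{-\nu}$ and $m_n$ by $a^d$. The clusters are unchanged and their measures are multiplied by $a^{d_f}$. The uniqueness in Theorem \ref{ThmMain} settles this case.

The inversion is a bi-Lipschitz map of $X_R$ onto itself. Let $L$ be the matrix of the trace on $W=X_R\cap\Gamma/n$, and let $h(x)=G_n(x,0)$. On $W$, the function $h$ is the potential of the hitting distribution of $W$ from $0$, so $Lh\ge0$. Thus $h(x)L_{xy}h(y)$ is a network. Its free field is $\phi/h$, and by \eqref{open} it has the same clusters. Its Green's function satisfies
\[
\frac{G_n(x,y)}{h(x)h(y)}\longrightarrow\frac{|x|^\nu|y|^\nu}{|x-y|^\nu}=|\psi(x)-\psi(y)|^{-\nu}.
\]
Move each vertex $x$ to $\psi(x)$ and give it the weight $|\psi'(x)|^dn^{-d}$. This is a second sequence approximating $(X_R,dx,g)$. Since $|\psi'|^d/h\to|\psi'|^{d_f}$ uniformly on $X_R$, Theorem \ref{ThmMain} shows that the law of $\mathcal C(X_R,dx,g)$ is invariant under $\mu\mapsto\psi_\ast(|\psi'|^{d_f}\mu)$. Let $R\to\infty$.
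\end{proof}

Finally, for nearest-neighbour networks the measures determine the limiting sets. In particular, the clusters of the random conductance models of the introduction have the same limit, as sets, as those of $\Z^d$ studied in \cite{CD26}.

\begin{corollary}\label{CorSets}
In Theorem \ref{ThmEuc}, assume that the network is a linear image of the nearest-neighbour graph $\Z^d$, with conductances bounded above and below. There is a coupling in which the following holds for all $\varepsilon,R>0$, with probability tending to $1$. Each rescaled cluster $K$ of diameter larger than $\varepsilon$ that meets $B(0,R)$ is matched with a non-zero $\mu_i$, and inside $B(0,R)$ each of the sets $K$ and $\operatorname{supp}\mu_i$ lies within distance $\varepsilon$ of the other.
\end{corollary}

\begin{proof}
Realise the convergence in conclusion (2) almost surely. The measures there are comparable to $n^{-d_f}$ times the counting measures.

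Given the bound of Theorem \ref{ThmArm}, Theorem 1.1 of \cite{DPR26} states the following. For $t\in(0,1]$, small $s$ and $u\ge C/s$, with probability at least $1-Cs^c$, every cluster of the open edges inside a given ball of radius $u$ that has diameter at least $tu$ has at least $(su)^{d_f}$ vertices. Apply this to finitely many balls whose radii are a small multiple of $\varepsilon n$. We find $\delta>0$ such that, with probability arbitrarily close to $1$ for large $n$, each $K$ in the statement has mass at least $\delta$ in $B(x,\varepsilon/2)$ for every $x\in K\cap B(0,R)$.

On this event and for large $n$, the partner $\mu_i$ of $K$ charges $B(x,\varepsilon)$ for all these $x$. It also belongs to a finite family of limit measures that does not depend on $n$. Each measure in this family gives a mass bounded below to the balls of radius $\varepsilon/2$ centred on $\operatorname{supp}\mu_i\cap B(0,R)$. Vague convergence then gives the other inclusion.
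\end{proof}

\end{document}
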